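\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Quoted}[Proposition]{Theorem}
\theoremstyle{remark}
\newtheorem{Remark}[Proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tT}{\widetilde{\mathcal{T}}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\jux}{\mathbin{\natural}}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[The Maslov Bundle and the Kummer--Vandiver Conjecture]{The Maslov Bundle of the Viterbo Transfer\\ and the Kummer--Vandiver Conjecture}
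\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L\subset T^*N$ be a closed exact Lagrangian. Kragh realized the Viterbo transfer as a map of Thom spectra $(\Lambda N)^{-TN}\to(\Lambda L)^{-TL+\eta}$, where the Maslov bundle $\eta$ is the transgression of the stable Gauss map of $L$. We prove that $TL$ is stably isomorphic to the pullback of $TN$, and that the Gauss map and $\eta$ have finite odd order. A prime can divide these orders only if, for some $k$, it divides both the order of $K_{4k}(\Z)$ and the order of the torsion in $H^{4k+1}(N;\Z)$. In particular both classes vanish in dimensions at most $13$. Conversely, for each prime $p$ dividing the order of some $K_{4k}(\Z)$ we construct an embedding for which both have order $p$. Thus they vanish for all closed exact Lagrangians in cotangent bundles if and only if the Kummer--Vandiver conjecture is true.
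\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $N$ be a closed connected smooth manifold, let $j\colon L\to T^*N$ be an exact Lagrangian embedding of a closed manifold, and write $\pi\colon L\to N$ for the projection. If $\nu$ is a stable normal bundle of $N$, then $TL\oplus\pi^*\nu$ is a Lagrangian subbundle of a trivial symplectic vector bundle. It therefore defines the \emph{stable Gauss map}
\[
 g\in[L,U/O]=KO^1(L).
\]
Write $\Lambda L$ for the free loop space. Up to sign, the \emph{Maslov bundle} $\eta\in KO^0(\Lambda L)$ of \cite[Section 14]{Kr1} is the composition
\begin{equation}\label{eq:eta}
 \Lambda L\xrightarrow{\Lambda g}\Lambda(U/O)\simeq U/O\times\Omega(U/O)\longrightarrow\Omega(U/O)\simeq\Z\times BO .
\end{equation}
It depends additively on $g$. The main theorem of \cite{Kr1} lifts Viterbo's transfer to a map of Thom spectra
\[
 (\Lambda j)_!\colon(\Lambda N)^{-TN}\longrightarrow(\Lambda L)^{-TL+\eta}
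\]
extending the usual transfer $N^{-TN}\to L^{-TL}$, and identifies the rank of $\eta$ with the Maslov index. This paper is about the virtual bundle $-TL+\eta$ in the target.

Several things have been learned about it since. By work of Abouzaid and Kragh \cite{Ab,Kr2} the map $\pi$ is a homotopy equivalence, and the rank of $\eta$ is zero. They also proved that $(\Lambda j)_!$ is an equivalence, and used this to constrain $g$ through the $J$-homomorphism \cite{AK}. Jin \cite{Jin} showed that $g$ is annihilated by the delooped $J$-homomorphism. Abouzaid, Courte, Guillermou and Kragh \cite{ACGK} showed that $g$ is zero on homotopy groups, so that $g=0$ when $N$ is a homotopy sphere. They left open whether $g$ is always null-homotopic. The difference $TL-\pi^*TN$ is killed by $2$ for elementary reasons, and by \cite{AACK} so is the normal invariant of $\pi$. The nearby Lagrangian conjecture would imply that all these classes vanish, but a counterexample to it has recently been announced \cite{OAI}. That example has a generating function, and hence has $g=0$.

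We prove the following. Recall that the algebraic $K$-groups $K_{4k}(\Z)$, $k\geq1$, are finite.

\begin{Theorem}\label{thm:1}
The bundle $TL$ is stably isomorphic to $\pi^*TN$, so that the Viterbo transfer is a map
\[
 (\Lambda j)_!\colon(\Lambda N)^{-TN}\longrightarrow(\Lambda L)^{-\pi^*TN+\eta}.
\]
The class $g$ has finite odd order, and the order of $\eta$ divides that of $g$.

Moreover, if a prime $p$ divides the order of $g$, then for some $k\geq1$ it divides both the order of $K_{4k}(\Z)$ and the order of the torsion subgroup of $H^{4k+1}(N;\Z)$.
\end{Theorem}

The appearance of $K_{4k}(\Z)$ is not caused by the method of proof.

\begin{Theorem}\label{thm:2}
Let $k\geq1$, and let $p$ be a prime dividing the order of $K_{4k}(\Z)$. Then there are a closed simply connected manifold $N$ and an exact Lagrangian embedding $L\to T^*N$ of a closed manifold for which $g$ and $\eta$ have order $p$, and $g$ is non-zero on the $(4k+1)$-skeleton of $L$.
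\end{Theorem}

The Kummer--Vandiver conjecture says that no prime $p$ divides the class number of the real cyclotomic field $\Q(\cos(2\pi/p))$. It is equivalent to the vanishing of $K_{4k}(\Z)$ for all $k\geq1$. Known cases of it give the following unconditional statement.

\begin{Corollary}\label{cor:uncond}
We have $g=0$ and $\eta=0$ unless some $H^{4k+1}(N;\Z)$ with $k\geq3$ has an element of prime order greater than $2^{31}$. In particular $g=0$ and $\eta=0$ whenever $\dim N\leq13$.
\end{Corollary}

\begin{Corollary}\label{cor:equiv}
The following are equivalent, where $L$ runs through all closed exact Lagrangians in cotangent bundles of closed manifolds.
\begin{enumerate}
\item The Maslov bundle of every $L$ is trivial.
\item The stable Gauss map of every $L$ is null-homotopic.
\item Every $L$ has a generating function.
\item The Kummer--Vandiver conjecture is true.
\end{enumerate}
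\end{Corollary}

In (3) the term is used as in \cite[Definition 2.1]{ACGK}, with no condition at infinity.

\begin{Remark}
We do not decide the Kummer--Vandiver conjecture, and no pair $(p,k)$ as in Theorem~\ref{thm:2} is known. Corollary~\ref{cor:equiv} shows that the question of whether $\eta$ always vanishes cannot be answered without deciding it. Note also that a Thom spectrum depends only on the underlying spherical fibration, and that of $\eta$ was already known to be trivial. The new information concerns the vector bundles themselves.
\end{Remark}

\noindent\textbf{Outline of proof of Theorems 1 and 2:}
The symplectic input is a theorem from \cite{ACGK}. It says that $g$ lifts to the homotopy quotient of Waldhausen's tube space $\T$ by $BO$, which acts through the rigid tube map $\rho\colon BO\to\T$. The vanishing of $g$ on homotopy groups was deduced there from B\"okstedt's theorem \cite{Bo} that $\rho$ is a rational equivalence. In Section~\ref{sec:tubes} we observe that a left inverse to $\rho$, even one which is only a map of spaces, forces $g$ itself to vanish.

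We build such left inverses, one prime at a time, from a torsion map to the loop space of $K(\Z)/\Sph$. This map is defined in Section~\ref{sec:torsion}. It is an integral form of the higher torsion of tubes, whose real version is studied in \cite{Ig,AIS}. At the prime $2$, treated in Section~\ref{sec:two}, the Steenrod algebra reduces everything to a calculation on $\pi_2$.

At an odd prime, periodicity reduces everything to degrees $4k\leq2p-2$. In Section~\ref{sec:units} we compute the torsion of rigid tubes modulo $p$ by comparing two homotopy equivalent lens spaces. The answer is a cyclotomic unit, and whether this unit is a $p$th power is the arithmetic question behind $K_{4k}(\Z)$. The comparison of lens spaces is modelled on Milnor's \cite{Mi1}, and the idea of computing higher torsion on finite cyclic groups is taken from Igusa \cite{Ig}. Section~\ref{sec:odd} completes the proof of Theorem~\ref{thm:1}.

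When the unit is a $p$th power, a generating family of rigid tubes is divisible by $p$. In Section~\ref{sec:examples} we turn this into a family of Legendrian spheres over a Moore space, and then into an embedded Lagrangian. The generating function and the rescaling which removes double points come from \cite{OAI}. What we add is that the family can be coned off wherever it is quadratic, and this produces the Gauss map. The argument is given in full and does not rely on the results of \cite{OAI}.

The facts we quote about $K(\Z)$ are stated in Appendix~\ref{app}, as (K1)--(K5).

\section{Tube Spaces and the Gauss Map}\label{sec:tubes}

In this section we state the two geometric theorems that we use, and derive a criterion for the vanishing of $g$. Corners of manifolds are always understood to be smoothed. A subscript $p$ on a space or spectrum denotes $p$-completion.

\subsection{Partitions}

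Let $E$ be a Euclidean space. A \emph{partition} over $E$ is a closed codimension $0$ submanifold $M\subset E\times\R$ which contains the half-space $E\times(-\infty,0]$ and agrees with it outside a compact set. Let $\Pa_r^m(E)$ be the space of partitions obtained from the half-space by attaching $r$ trivial $m$-handles.

There are two stabilizations. The first, \emph{thickening} by a Euclidean space $E'$, takes $M$ to the union of the half-space over $E\oplus E'$ with $M\times D(E')$. The second thickens the complement of $M$ instead, and so raises $m$. Let $\Pa_r$ be the colimit under both. Placing partitions side by side along the first coordinate of $E$ defines
\[
 \jux\colon\Pa_r\times\Pa_s\to\Pa_{r+s}.
\]
Let $\Pa_\infty$ be the colimit under adding one standard handle on the left.

The \emph{tube space} is $\T=\Pa_1$. For an $m$-dimensional subspace $V\subset E$, the \emph{rigid tube} $T_V$ is the union of the half-space with a tubular neighborhood of the upper unit hemisphere in $V\oplus\R$. In the colimit this defines $\rho\colon BO\to\T$.

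Let $GL_r(\Sph)$ be the monoid of stable self-equivalences of a wedge of $r$ spheres, so that $GL_1(\Sph)=G$. Recording the homotopy type and then the homology of a partition gives maps
\[
 \lambda\colon\Pa_r\longrightarrow BGL_r(\Sph)\longrightarrow BGL_r(\Z),
\]
under which $\jux$ corresponds to block sum. The plus construction $BGL_\infty(\Sph)^+$ is the base point component $A(*)_0$ of Waldhausen's $A(*)$.

\begin{Quoted}[Waldhausen \cite{Wa2,Wa3}, see also \cite{WJR}]\label{thm:wald}
There is an equivalence $\Pa_\infty^+\simeq Q_0S^0$ under which $\Pa_\infty^+\to A(*)_0$ is the unit map. The square
\[
\xymatrix{
 \T\ar[r]\ar[d]&\Pa_\infty^+\ar[d]\\
 BG\ar[r]&A(*)_0}
\]
is homotopy cartesian, and its vertical fiber is the stable $h$-cobordism space of a point. The composition $BO\xrightarrow{\rho}\T\to BG$ is the $J$-homomorphism.
\end{Quoted}

This fiber is simply connected by the theorems of Smale and Cerf. Hence $\rho$ is an isomorphism on $\pi_1$, and the universal cover $\tT$ is the pullback of $\T$ to $BSG$. It classifies families of tubes with a chosen generator of their reduced homology. We also write $\rho$ for the lift $BSO\to\tT$.

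\subsection{A vanishing criterion}

\begin{Quoted}[{\cite[Theorem D and Section 4]{ACGK}}]\label{thm:acgk}
There is a homotopy fiber sequence
\[
 \Z\times\T\longrightarrow X\longrightarrow U/O
\]
whose connecting map is identified with $\mathrm{id}\times\rho$ by an equivalence $\Omega(U/O)\simeq\Z\times BO$. For every closed exact Lagrangian $L\subset T^*N$, the stable Gauss map lifts to $X$.
\end{Quoted}

In the notation of \cite{ACGK}, our $X$ is $|B(\T_\infty,\mathcal Q)|$ and our $\T$ is $\mathcal W_\infty$.

The connecting map is bijective on $\pi_0$ and $\pi_1$. So $X$ is simply connected and $\pi_2X\to\pi_2(U/O)$ is zero. It follows that $X\to U/O$ lifts to the $2$-connected cover $\cB$ of $U/O$, and we get a fiber sequence of simply connected spaces
\begin{equation}\label{eq:fib}
 BSO\simeq\Omega\cB\xrightarrow{\ \rho\ }\tT\longrightarrow X\longrightarrow\cB .
\end{equation}
It remains a fiber sequence after $p$-completion.

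Choose a lift of $g$ to $X$, and let $\gamma\in[L,\cB]$ be its image. The group $[L,\cB]$ is finitely generated and abelian, and $[L,\cB_p]=[L,\cB]\otimes\Z_p$. The order of $g$ divides that of $\gamma$.

\begin{Lemma}\label{lem:criterion}
Let $p$ be a prime, and let $\cB_p\simeq\cB'\times\cB''$ be a splitting of infinite loop spaces. Suppose that there is a map $r\colon\tT_p\to Y$ for which
\[
 \Omega\cB'\longrightarrow\Omega\cB_p\xrightarrow{\ \rho\ }\tT_p\xrightarrow{\ r\ }Y
\]
is a weak equivalence. If the $\cB''$-component of $\gamma$ vanishes, then $\gamma$ vanishes in $[L,\cB_p]$.
\end{Lemma}

\begin{proof}
Let $X'$ be the homotopy pullback of $X_p\to\cB_p$ to $\cB'$. By assumption the map $L\to X_p$ lifts to $X'$, so it is enough to show that $X'\to\cB'$ is null-homotopic. The space $X'$ is connected, and there is a fiber sequence
\[
 \Omega\cB'\longrightarrow\tT_p\xrightarrow{\ i\ }X'\longrightarrow\cB'.
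\]
The map $(r,i)\colon\tT_p\to Y\times X'$ is a map over $X'$ which is an equivalence on fibers. Hence it is an equivalence, and $i$ has a section up to homotopy. The composition of $i$ with $X'\to\cB'$ is null, and therefore so is $X'\to\cB'$.
\end{proof}

\section{The Torsion Map}\label{sec:torsion}

In this section we define the map from which the left inverses are built, and compute it in the first degree where $\Sph$ and $\Z$ differ at a given prime.

Let $C$ be the cofiber of the unit map $\Sph\to K(\Z)$. By Theorem~\ref{thm:wald}, the homotopy fiber of $\Pa_\infty^+\to BGL(\Z)^+$ is $\Omega^{\infty+1}C$. Let $F$ be the homotopy fiber of $A(*)_0\to BGL(\Z)^+$. The map $BSG\to BGL_1(\Z)$ has a canonical null-homotopy, so the theorem gives a homotopy cartesian square
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{
 \tT\ar[r]^-{\tau}\ar[d]&\Omega^{\infty+1}C\ar[d]\\
 BSG\ar[r]^-{\phi}&F.}}
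\end{equation}
We call $\tau$ the \emph{torsion map}. For $k\geq1$ we fix a generator $v_k\in\pi_{4k}BSO\cong\Z$ and put
\[
 t_k=\tau_*\rho_*v_k\in\pi_{4k+1}C .
\]

\begin{Lemma}\label{lem:bottom}
Let $p$ be any prime.
\begin{enumerate}
\item The map $\tau$ is a $p$-local isomorphism on $\pi_i$ for $i\leq2p-4$.
\item The map $\tau\rho$ takes a generator of $\pi_{2p-2}BSO$ to an element of $\pi_{2p-1}C$ which is not divisible by $p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We follow Waldhausen's calculation of the first homotopy group of $F$ \cite{Wa1}. The fiber of $BGL_\infty(\Sph)\to BGL(\Z)$ is simply connected. For $i\geq2$ its $i$th homotopy group is the group $M_\infty(\pi_{i-1}\Sph)$ of finite matrices, on which $GL(\Z)$ acts by conjugation. The first $p$-torsion in $\pi_*\Sph$ is a copy of $\Z/p$ in degree $2p-3$. By the Serre spectral sequence, the $p$-local homology of the pair $(BGL(\Z),BGL_\infty(\Sph))$ vanishes in degrees at most $2p-2$, and in degree $2p-1$ it is
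\[
 H_0(GL(\Z);M_\infty(\Z/p))\cong\Z/p .
\]
The isomorphism is the trace, so this group is generated by $1\times1$ matrices.

The plus construction does not change homology, and it yields an infinite loop map which is an isomorphism on $\pi_1$. So the relative Hurewicz theorem applies. It shows that $F$ is $p$-locally $(2p-3)$-connected, and that $\phi$ is a $p$-local isomorphism on $\pi_{2p-2}$, both groups being $\Z/p$.

Since $BSG$ is also $p$-locally $(2p-3)$-connected, (1) follows from the square \eqref{eq:square}. For (2), recall that the first $p$-torsion of $\pi_*\Sph$ lies in the image of $J$. Hence a generator of $\pi_{2p-2}BSO$ maps to a generator of $\pi_{2p-2}(F)_{(p)}\cong\Z/p$. This map factors through $\tau\rho$.
\end{proof}

\section{The Prime Two}\label{sec:two}

In this section we prove the following proposition.

\begin{Proposition}\label{prop:two}
There is a map $r\colon\tT_2\to BSO_2$ such that $r\rho\colon BSO_2\to BSO_2$ is an equivalence.
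\end{Proposition}

We first recall the well-known reason why only $\pi_2$ has to be considered.

\begin{Lemma}\label{lem:atomic}
A self-map $f$ of $BSO_2$ which is non-zero on $\pi_2$ is an equivalence.
\end{Lemma}

\begin{proof}
We have $H^*(BSO_2;\F_2)=\F_2[w_2,w_3,\dots]$. Modulo decomposables, write $f^*w_{m+1}\equiv a_mw_{m+1}$ for $m\geq1$. By assumption $a_1=1$. The Wu formula gives
\[
 Sq^iw_{m+1}\equiv\binom{m}{i}w_{m+i+1},
\]
so $a_m=a_{m+i}$ whenever $\binom mi$ is odd. This is the case when $i$ is the largest power of $2$ dividing $m$. Iterating the step $m\mapsto m+i$ leads from $1$ through all powers of $2$, and from any $m$ to a power of $2$. Hence $a_m=1$ for all $m$. So $f^*$ is surjective, and thus bijective. A mod $2$ cohomology equivalence of $2$-complete spaces is an equivalence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Let $c\colon KO_2\to KU_2$ be complexification, whose fiber is $\Sigma KO_2$. Let $J$ and $J'$ be the fibers of $\psi^3-1\colon KO_2\to KO_2$ and of $c\circ(\psi^3-1)$. There is a fiber sequence
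\[
 J\longrightarrow J'\longrightarrow\Sigma KO_2 .
\]
On $\pi_4$ the maps $\psi^3-1$ and $c$ are multiplication by $8$ and $2$, so $\pi_3J=\Z/8$ and $\pi_3J'=\Z/16$. Hence $\pi_3J'\to\pi_3\Sigma KO_2=\Z/2$ is surjective. By (K2) we obtain a map $K(\Z)\to\Sigma KO_2$ which is surjective on $\pi_3$. As $\pi_0\Sigma KO_2=0$, it extends to a map
\[
 e\colon C\to\Sigma KO_2 .
\]

The unit $\pi_2\Sph\to K_2(\Z)$ is injective, since it is already injective into $\pi_2KO$. So $\pi_3C\otimes\Z_2$ is a quotient of the cyclic group $K_3(\Z)\otimes\Z_2$. By Lemma~\ref{lem:bottom}(2) it is generated by the image of $\pi_2BSO$. It follows that
\[
 BSO\xrightarrow{\ \rho\ }\tT\xrightarrow{\ \tau\ }\Omega^{\infty+1}C\xrightarrow{\ e\ }\Omega^\infty KO_2
\]
is non-zero on $\pi_2$. Since $\tT$ is simply connected, $e\tau$ lifts to $BSO_2$, and the lift extends over $\tT_2$. Call the result $r$ and apply Lemma~\ref{lem:atomic}.
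\end{proof}

\section{Rigid Tubes and Cyclotomic Units}\label{sec:units}

Throughout this section $p$ is an odd prime and $2\leq2k\leq p-3$. Cohomology has coefficients in $\F_p$. Let $\zeta=e^{2\pi i/p}$, and put
\begin{equation}\label{eq:xi}
 \xi_k=\prod_{a=1}^{p-1}(1-\zeta^a)^{a^{2k}}\in\Q(\zeta)^\times .
\end{equation}
We write $\equiv$ for equality in $\Q(\zeta)^\times$ modulo $p$th powers. The automorphism $\zeta\mapsto\zeta^a$ takes $\xi_k$ to an element $\equiv\xi_k^{a^{-2k}}$. We will prove the following.

\begin{Proposition}\label{prop:units}
The element $t_k$ is divisible by $p$ if and only if $\xi_k$ is a $p$th power in $\Q(\zeta)$.
\end{Proposition}

Since $4k+1\leq2p-5$, we have $\pi_{4k+1}(C)_{(p)}=K_{4k+1}(\Z)_{(p)}$, and we regard $t_k$ as an element of this group.

\subsection{Torsion classes}

Let $\beta\in H^{4k+1}(BGL(\Z))$ be primitive with respect to block sum. By Theorem~\ref{thm:wald}, the reduced cohomology of $\Pa_\infty$ vanishes in degrees below $2p-3$. Regarding $\lambda$ as an inclusion, we see that $\beta$ has a unique lift
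\[
 \tilde\beta\in H^{4k+1}(BGL(\Z),\Pa_\infty).
\]
The canonical null-homotopy of $\lambda$ on $\tT$ maps the pair $(\mathrm{Cone}\,\tT,\tT)$ to $(BGL(\Z),\Pa_\infty)$. Pulling back $\tilde\beta$ gives a class $\tau_\beta\in H^{4k}(\tT)$. By the definition of $\tau$,
\begin{equation}\label{eq:pairing}
 \inner{\tau_\beta,\rho_*v_k}=\pm\inner{\beta,t_k}.
\end{equation}

More generally, let $B$ be a finite complex, let $y,y'\colon B\to\Pa_r$ be families, and let $\alpha$ be an isomorphism from the local system $\lambda y$ to the local system $\lambda y'$. These data define a map of pairs $B\times(I,\partial I)\to(BGL(\Z),\Pa_\infty)$. Pulling back $\tilde\beta$ gives
\[
 \delta(y,y',\alpha)\in H^{4k+1}(B\times(I,\partial I))\cong H^{4k}(B).
\]
The mapping torus of an automorphism $\alpha$ of a local system on $B$ is classified by a map $B\times S^1\to BGL(\Z)$. We let $c_\beta(\alpha)\in H^{4k}(B)$ be the slant product of the pullback of $\beta$ with $[S^1]$. It is additive in $\alpha$.

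\begin{Lemma}\label{lem:delta}
The classes $\delta$ have the following properties.
\begin{enumerate}
\item They are additive under composition of isomorphisms, and $\delta(y,y',\alpha)=0$ if $\alpha$ is induced by a homotopy from $y$ to $y'$.
\item $\delta(y,y,\alpha)=c_\beta(\alpha)$.
\item If $y,y'\colon B\to\tT$, and $1$ denotes the isomorphism matching the chosen generators, then $\delta(y,y',1)=\pm(y^*\tau_\beta-y'^*\tau_\beta)$.
\item For any $z\colon B\to\Pa_s$ we have $\delta(y\jux z,y'\jux z,\alpha\oplus1)=\delta(y,y',\alpha)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The first three are immediate from the definitions. For (4), placing $z$ on the right defines a map of pairs
\[
 \mu\colon(BGL(\Z),\Pa_\infty)\times B\longrightarrow(BGL(\Z),\Pa_\infty).
\]
It is enough to show that $\mu^*\tilde\beta=\tilde\beta\times1$. Since $H^{4k}(\Pa_\infty\times B)=H^{4k}(B)$, the group containing these two classes injects into $H^{4k+1}(BGL(\Z)\times B)$. By primitivity the image of $\mu^*\tilde\beta$ there is $\beta\times1+1\times z^*\lambda^*\beta$. The last term vanishes because $\lambda^*\beta=0$.
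\end{proof}

\subsection{Two representations}

Let $C_p$ be the cyclic group with generator $t$. Let $\chi^a$ be the oriented plane on which $t$ acts by $\zeta^a$, and let $x\in H^2(BC_p)$ be the Euler class of $\chi^1$. From now on $B$ is a finite skeleton of $BC_p$ of dimension greater than $4k+1$, so that $H^{4k}(B)=\F_p\,x^{2k}$.

Choose integers $n_1,\dots,n_{p-1}$ with
\[
 n_a\equiv a^{-2k}\pmod p,\qquad n_a\equiv0\pmod{p-1},\qquad\textstyle\sum_an_a=0 .
\]
This is possible because $\sum_aa^{-2k}\equiv0\pmod p$. Write $\sum_an_a\chi^a=V-V'$, where $V$ and $V'$ are sums of the $\chi^a$ of the same real dimension $m$. Note that $m\geq2(p-1)\geq8$. We use the same letters for the associated maps $B\to BSO$.

Let $s_i\in H^{4i}(BSO)$ be the $i$th Newton polynomial in the Pontryagin classes, so that $s_i(\chi^a)=a^{2i}x^{2i}$. Since $k<p$, the classes $s_1,\dots,s_k$ are polynomial generators in degrees at most $4k$. Write
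\[
 \rho^*\tau_\beta=a_\beta s_k+(\text{a polynomial in }s_1,\dots,s_{k-1}).
\]
By Bott's integrality theorem $\inner{s_k,v_k}$ is the reduction of $\pm k(2k-1)!$ or of twice this number, and so is non-zero. Hence \eqref{eq:pairing} gives
\begin{equation}\label{eq:abeta}
 \inner{\beta,t_k}=0\iff a_\beta=0 .
\end{equation}
The sum $\sum_an_aa^{2i}$ is $0$ modulo $p$ for $0<i<k$, and is $-1$ for $i=k$. Therefore
\begin{equation}\label{eq:diff}
 V^*\rho^*\tau_\beta-V'^*\rho^*\tau_\beta=-a_\beta x^{2k}.
\end{equation}

We now use the classical theory of lens spaces \cite{Mi2,Co}. Since $\prod_aa^{n_a}\equiv1\pmod p$, there is a homotopy equivalence
\[
 f\colon S(V)/C_p\to S(V')/C_p
\]
inducing the identity on $\pi_1=C_p$. Every element of $Wh(C_p)$ is represented by a unit of $\Z[C_p]$. So we may choose a unit $u$ such that
\begin{equation}\label{eq:simple}
 f\vee u\colon S(V)/C_p\vee S^{m-1}\longrightarrow S(V')/C_p\vee S^{m-1}
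\end{equation}
is a simple homotopy equivalence. Here the second summand is mapped by $u$ times the class of its inclusion.

The image of the torsion of $f$ in $\Q(\zeta)^\times/\{\pm\zeta^i\}$ is the quotient of the two Reidemeister torsions. Up to inversion this is $\prod_a(1-\zeta^{\bar a})^{n_a}$, where $a\bar a\equiv1\pmod p$. After multiplying $u$ by a trivial unit $\pm t^i$ we therefore have
\begin{equation}\label{eq:uxi}
 u(\zeta)\equiv\xi_k^{\pm1}.
\end{equation}

\subsection{An equivariant isotopy}

Put $U=(V\oplus V')^{\oplus2}$ and $E=\R\oplus U$, and form $\jux$ along the trivial summand. Let $\Pi$ be a $C_p$-invariant partition over $E$ consisting of one free orbit of trivial $m$-handles. Both $T_V\jux\Pi$ and $T_{V'}\jux\Pi$ have $m$th homology $\Z\oplus\Z[C_p]$.

\begin{Lemma}\label{lem:isotopy}
There is an isotopy through $C_p$-invariant partitions from $T_V\jux\Pi$ to $T_{V'}\jux\Pi$. It induces an automorphism $\alpha$ of $\Z\oplus\Z[C_p]$ which preserves the summand $\Z$, and which acts on the quotient $\Z[C_p]$ by $u$ times a trivial unit.
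\end{Lemma}

\begin{proof}
Let $Z=(\R\times(U\setminus0))/C_p$. This is a manifold of dimension $4m+1$ whose universal cover is $(4m-2)$-connected. Let $R\subset Z$ be a closed tubular neighborhood of $S(V)/C_p$ with one trivial $(m-1)$-handle attached. Define $R'$ in the same way from $V'$.

By \eqref{eq:simple} there is a simple homotopy equivalence $R\to R'$. As a map to $Z$ it is homotopic to the inclusion, because the two maps agree on $\pi_1$ and $R$ has handles of index at most $m-1$. By general position, an ambient isotopy of $Z$ carries $R$ into the interior of $R'$ by a map in this homotopy class. The spines of $R$ and $R'$ have codimension at least $3$, so the region between the two boundaries is an $h$-cobordism. Its torsion vanishes by excision, and by the $s$-cobordism theorem it is a collar. Thus a compactly supported isotopy of $Z$ takes $R$ onto $R'$.

Lift it to an equivariant isotopy of $E$ taking the preimage $\tilde R$ to $\tilde R'$. On $H_{m-1}=\Z\oplus\Z[C_p]$ it induces $\pm1\oplus t^iu$ for some $i$. Let $D\subset E$ be a large ball centered at $0$, and define the partition
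\[
 \Sigma\tilde R=\bigl(E\times(-\infty,0]\bigr)\cup\bigl(\tilde R\times[0,1]\bigr)\cup\bigl(D\times[1,2]\bigr).
\]
It is homotopy equivalent to the suspension of $\tilde R$. We obtain an invariant isotopy from $\Sigma\tilde R$ to $\Sigma\tilde R'$ which induces $\pm1\oplus t^iu$ on $H_m$.

It remains to compare $\Sigma\tilde R$ with $T_V\jux\Pi$. Without the handles, $\tilde R$ is a tubular neighborhood of $S(V)$. In that case, shrinking $D\times[1,2]$ to a neighborhood of $D(V)\times\{3/2\}$ gives an invariant isotopy to $T_V$. Each $(m-1)$-handle $h$ of $\tilde R$ contributes an $m$-handle $h\times[0,1]$. So, up to invariant isotopy, $\Sigma\tilde R$ is obtained from $T_V$ by attaching one free orbit of $m$-handles inside the closed complement $W$ of $T_V$. The same is true of $T_V\jux\Pi$.

Now $W\simeq S^{3m+1}$, and $\partial W$ is a punctured $S^m\times S^{3m+1}$. Hence $(W,\partial W)$ is $m$-connected. The fixed set has codimension $4m$, so the pair is still $m$-connected after we remove the fixed set and divide by $C_p$. By general position, any two properly embedded $m$-discs in this quotient are isotopic. This gives an invariant isotopy from $\Sigma\tilde R$ to $T_V\jux\Pi$. It preserves the subgroup $H_m(T_V)=\Z$ and takes handles to handles, so it acts on the quotient by a trivial unit. Do the same for $V'$, and compose the three isotopies.
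\end{proof}

\begin{Lemma}\label{lem:key}
We have $a_\beta x^{2k}=\pm c_\beta(u)$, where $u$ acts on the local system $\Z[C_p]$ by multiplication.
\end{Lemma}

\begin{proof}
Choose a complement to the vector bundle over $B$ associated with $U$. Given an invariant partition over $E$, apply the Borel construction and thicken fiberwise by this complement. The result is a family $B\to\Pa_r$, whose local system is the homology of the partition. This construction respects isotopies and $\jux$. It takes $T_V$ to $y=\rho V$ and $T_{V'}$ to $y'=\rho V'$. Let $z$ be the family coming from $\Pi$. Lemmas~\ref{lem:isotopy} and~\ref{lem:delta} give
\[
 0=\delta(y\jux z,y'\jux z,\alpha)=\delta(y\jux z,y'\jux z,1)+c_\beta(\alpha)=\delta(y,y',1)+c_\beta(\alpha).
\]
By Lemma~\ref{lem:delta}(3) and \eqref{eq:diff}, we have $\delta(y,y',1)=\pm a_\beta x^{2k}$.

It remains to see that $c_\beta(\alpha)=c_\beta(u)$. Since $c_\beta$ is a homomorphism to a group of odd order, it vanishes on every element which is conjugate to its inverse. This applies to signs. It also applies to the unipotent triangular automorphisms of $\Z\oplus\Z[C_p]$, by conjugating with $(-1)\oplus1$. Finally, inversion in $C_p$ is realized by conjugation in $GL(\Z[C_p])$ and acts trivially on $x^{2k}$. Hence $c_\beta(t)=c_\beta(t^{-1})$, and $c_\beta(t)=0$. The automorphism $\alpha$ is a product of $1\oplus u$ and elements of these three kinds.
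\end{proof}

\subsection{Detecting the unit}

\begin{proof}[Proof of Proposition~\ref{prop:units}]
Suppose first that $\xi_k$ is a $p$th power. By \eqref{eq:uxi} we have $u(\zeta)=w^p$ for a unit $w\in\Z[\zeta]$. The ring $\Z[C_p]$ is the fiber product of $\Z[\zeta]$ and $\Z$ over $\F_p$. So $(w^{p-1},1)$ is a unit of $\Z[C_p]$, and its $p$th power is $u^{p-1}$. Hence $c_\beta(u)=0$. By Lemma~\ref{lem:key} and \eqref{eq:abeta}, we get $\inner{\beta,t_k}=0$ for every primitive $\beta$.

The Hurewicz map of a connective spectrum is a $p$-local isomorphism in degrees below $2p-3$. So every homomorphism $K_{4k+1}(\Z)\to\F_p$ is given by a cohomology class of the spectrum $K(\Z)$, and such a class restricts to a primitive class on $BGL(\Z)^+$. It follows that $t_k$ is divisible by $p$.

Now suppose that $\xi_k$ is not a $p$th power. By the Chebotarev theorem there are a prime $q\equiv1\pmod p$ and a homomorphism $\Z[\zeta]\to\F_q$, $\zeta\mapsto\bar\zeta$, such that $u(\bar\zeta)$ is not a $p$th power in $\F_q^\times$. Write $H^*(B\F_q^\times)=\F_p[X]\otimes\Lambda[Y]$. Here $X$ is the first Chern class of a faithful complex character, and $Y\colon\F_q^\times\to\F_p$ is a surjective homomorphism.

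By Quillen \cite{Qu}, restriction to the diagonal matrices embeds $H^*(BGL_n(\F_q))$ in
\[
 \F_p[X_1,\dots,X_n]\otimes\Lambda[Y_1,\dots,Y_n].
\]
The image is generated by the elementary symmetric polynomials in the $X_i$ and their images under the derivation $d$ with $dX_i=Y_i$, compatibly with stabilization. So there is a class in $H^{4k+1}(BGL(\F_q))$ which restricts to
\[
 \frac1{2k+1}\,d\Bigl(\sum_iX_i^{2k+1}\Bigr)=\sum_iY_iX_i^{2k}.
\]
It is primitive because this expression is additive. Let $\beta$ be its pullback to $BGL(\Z)$.

Over $\F_q$ the regular representation splits into lines indexed by $a\in\Z/p$. On the $a$th line, $t$ acts by $\bar\zeta^a$ and $u$ acts by $u(\bar\zeta^a)$. Consider the corresponding character on $B\times S^1$. The class $X$ is integral, so it pulls back to $\kappa ax$ for a constant $\kappa\neq0$. The class $Y$ pulls back to a class whose slant product with $[S^1]$ is $Y(u(\bar\zeta^a))$. By \eqref{eq:uxi}, for $a\neq0$ this equals $a^{-2k}Y(u(\bar\zeta))$. Thus
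\[
 c_\beta(u)=\pm\sum_{a=1}^{p-1}Y(u(\bar\zeta^a))\,(\kappa ax)^{2k}=\pm(p-1)\,\kappa^{2k}\,Y(u(\bar\zeta))\,x^{2k}\neq0 .
\]
By Lemma~\ref{lem:key} and \eqref{eq:abeta} we have $\inner{\beta,t_k}\neq0$, so $t_k$ is not divisible by $p$.
\end{proof}

\section{The Odd Primes and the Proof of Theorem 1}\label{sec:odd}

Fix an odd prime $p$. Call $k\geq1$ \emph{exceptional} if $p$ divides the order of $K_{4k}(\Z)$, and \emph{ordinary} otherwise. By (K3) this depends only on $k$ modulo $(p-1)/2$, and $(p-1)/2$ itself is ordinary. In this section we prove the following proposition and deduce Theorem~\ref{thm:1}.

\begin{Proposition}\label{prop:odd}
\leavevmode
\begin{enumerate}
\item There is a map $r\colon\tT_p\to Y$, where $Y$ has homotopy only in the degrees $4k$ with $k$ ordinary, such that $r\rho\colon BSO_p\to Y$ is an isomorphism on homotopy groups in these degrees.
\item If $k$ is exceptional, then $\rho_*v_k\in\pi_{4k}\T$ is divisible by $p$.
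\end{enumerate}
\end{Proposition}

Let $\ell$ be the connective $p$-complete Adams summand. Let $\pi_n(-;\Z/p)$ denote homotopy classes of based maps from $S^{n-1}\cup_pe^n$. For $n\geq3$ there is an Adams map between these Moore spaces which is an isomorphism on $K$-theory \cite{CN}. It gives an operation
\[
 \pi_n(-;\Z/p)\longrightarrow\pi_{n+2p-2}(-;\Z/p),
\]
natural for all maps of based spaces. The operation is bijective for $BSO$ when $n\geq4$, and for $\Omega^\infty\Sigma^{4k}\ell$ when $n\geq4k$. Also $\pi_n(-)/p$ injects naturally into $\pi_n(-;\Z/p)$.

\begin{proof}[Proof of Proposition~\ref{prop:odd}]
(1) Let $k\leq(p-1)/2$ be ordinary. By (K5) there is a map $K(\Z)\to\Sigma^{4k+1}\ell$ which is a $p$-adic isomorphism on $\pi_{4k+1}$. The target has $\pi_0=0$, so the map extends over $C$. The groups $\pi_{4k}\Sph$ and $\pi_{4k+1}\Sph$ have no $p$-torsion, so the extension is again a $p$-adic isomorphism on $\pi_{4k+1}$. Composing with $\tau$ gives
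\[
 r_k\colon\tT_p\to\Omega^\infty\Sigma^{4k}\ell .
\]
The element $t_k$ is not divisible by $p$. For $2k=p-1$ this is Lemma~\ref{lem:bottom}(2). For $2k\leq p-3$ it follows from Proposition~\ref{prop:units}, (K3) and (K4).

So $r_k\rho$ is an isomorphism on $\pi_{4k}(-;\Z/p)$. By the Adams operation on mod $p$ homotopy just described, it is an isomorphism on $\pi_n(-;\Z/p)$ for all $n=4k+i(2p-2)$, $i\geq0$. In these degrees both homotopy groups are $\Z_p$, and the mod $p$ groups are their reductions. Hence $r_k\rho$ is an isomorphism on $\pi_n$. Take $r$ to be the product of the $r_k$.

(2) Write $k=k_0+i(p-1)/2$ with $2\leq2k_0\leq p-3$ and $i\geq0$. By (K3), (K4) and Proposition~\ref{prop:units}, the element $t_{k_0}$ is divisible by $p$. By Lemma~\ref{lem:bottom}(1), so is $\rho_*v_{k_0}$. Thus $\rho$ is zero on $\pi_{4k_0}(-;\Z/p)$. Applying the Adams map $i$ times shows that it is zero on $\pi_{4k}(-;\Z/p)$, which is the claim.
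\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Apply Lemma~\ref{lem:criterion} at the prime $2$, with $\cB''=*$ and the map of Proposition~\ref{prop:two}. We get that $\gamma$ vanishes in $[L,\cB]\otimes\Z_2$. So $\gamma$, and therefore $g$, has finite odd order. By \eqref{eq:eta} the order of $\eta$ divides that of $g$.

The map $U/O\to BO$ respects direct sums and takes $g$ to $TL-\pi^*TN$. So this class has odd order. Its complexification is zero, and hence it is also killed by $2$. Therefore it vanishes.

Now let $p$ be odd, and assume that $H^{4k+1}(N;\Z)$ has no $p$-torsion for any exceptional $k$. Since $\pi$ is a homotopy equivalence \cite{Ab,Kr2}, the same holds for $L$. We must show that $\gamma$ vanishes in $[L,\cB_p]$. In the Adams splitting
\[
 \cB_p\simeq\prod_{k=1}^{(p-1)/2}\Omega^\infty\Sigma^{4k+1}\ell ,
\]
let $\cB'$ be the product of the ordinary factors and $\cB''$ the product of the exceptional ones.

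The terms of the Atiyah--Hirzebruch spectral sequence which contribute to $[L,\cB'']$ are the groups $H^{4k+1}(L;\Z_p)$ with $k$ exceptional. They are torsion-free. All differentials have torsion image, so by induction on the page none of them hits these terms. Hence $[L,\cB'']$ is torsion-free. Since $\gamma$ has finite order, its $\cB''$-component vanishes. Lemma~\ref{lem:criterion} and Proposition~\ref{prop:odd}(1) finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uncond}]
Let $p$ and $k$ be as in the last part of Theorem~\ref{thm:1}. By (K1) we have $k\geq3$. By (K3) the Kummer--Vandiver conjecture fails at $p$, so $p>2^{31}$ by \cite{HHO}. If $\dim N\leq13$, then $H^{13}(N;\Z)$ is $0$, $\Z$ or $\Z/2$, and the higher groups vanish.
\end{proof}

\section{Lagrangians With a Non-trivial Maslov Bundle}\label{sec:examples}

In this section we prove Theorem~\ref{thm:2}. Let $p$ divide the order of $K_{4k}(\Z)$. By (K1) the prime $p$ is odd, so by Proposition~\ref{prop:odd}(2) the element $\rho_*v_k$ is divisible by $p$.

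Let $P_0$ be the mapping cylinder of a degree $p$ self-map of $S^{4k}$, and let $S\subset P_0$ be its source end. Attaching a disc $D$ along $S$ gives the Moore space
\[
 P=P_0\cup_SD\simeq S^{4k}\cup_pe^{4k+1}.
\]

\subsection{Homogeneous functions}

Let $\cG_n$ be the space of smooth functions $h$ on $\R^n\setminus0$ which are positively homogeneous of degree $2$ and have no critical points. By Euler's identity, the last condition says that $0$ is a regular value of $h|_{S^{n-1}}$. For a subspace $W\subset\R^n$, let $A_W$ be $-1$ on $W$ and $+1$ on $W^\perp$. Then $h_W(w)=\frac12\inner{A_Ww,w}$ lies in $\cG_n$.

\begin{Lemma}\label{lem:homog}
For all large $n$ there is a map $P_0\to\cG_n$ whose restriction to $S$ has the form $y\mapsto h_{W(y)}$, where the stable class of the bundle $W\to S$ is $v_k$.
\end{Lemma}

\begin{proof}
Since $\rho_*v_k$ is divisible by $p$, there is a map $P_0\to\T$ which is the family of rigid tubes of $v_k$ over $S$. By compactness we may take it to be a family of partitions of $\R^{n-2}\times\R$. Their closures in $\R^{n-1}\cup\infty=S^{n-1}$ form a family of compact codimension $0$ submanifolds.

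The closure of $T_V$ is the union of a hemisphere and a tubular neighborhood of one half of the great sphere $S(V\oplus\R)$. Pushing the hemisphere onto a neighborhood of the other half gives an isotopy to the domain $\{h_{V\oplus\R}\leq0\}$. The isotopy can be chosen $O(V)\times O(V^\perp)$-invariant, and is then defined for all $V$ at once. So we may assume that over $S$ the family consists of these domains.

For a given domain, consider the functions on $S^{n-1}$ which have $0$ as a regular value, are negative in the interior, and are positive outside. They form a non-empty convex set. With a partition of unity we choose such functions over $P_0$, extending the $h_{V\oplus\R}$ over $S$. Finally extend them homogeneously.
\end{proof}

\subsection{The embedding}

Fix $n>4k+2$ as in the lemma. Let $B$ be the boundary of a smooth regular neighborhood of $P$ in a Euclidean space of large dimension. This is a closed simply connected manifold. By general position there are maps $i\colon P\to B$ and $f\colon B\to P$ with $fi\simeq\mathrm{id}$. Put
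\[
 N=B\times S^{n-1}.
\]

Extend the family of Lemma~\ref{lem:homog} constantly along an open collar of $S$ in $D$. Let $O_0\subset B$ be the preimage under $f$ of the union of $P_0$ and this collar, and let $O_1$ be the preimage of the interior of $D$. Then $B=O_0\cup O_1$, and $O_1\neq\emptyset$ because $f$ is non-zero on $H_{4k+1}(-;\F_p)$. After a slight shrinking and a smooth approximation we have a smooth family
\[
 h_b\in\cG_n,\quad b\in O_0,\qquad\text{with }h_b=h_{W(b)}\text{ for }b\in O_0\cap O_1 .
\]
Choose a smooth function $\varphi$ on $B$ which has support in $O_0$ and equals $1$ on an open neighborhood $O$ of $B\setminus O_1$. For $v\in S^{n-1}$ and $w\in\R^n\setminus0$ define
\begin{align*}
 F_0(b,v,w)&=\inner{v,w}-h_b(w),&&b\in O,\\
 F_1(b,v)&=\varphi(b)h_b(v),&&b\in O_1,
\end{align*}
where $F_1$ is extended by zero outside $O_0$.

We regard $F_0$ as a generating function with fiber variable $w$. Its fiberwise critical set is given by $v=\nabla h_b(w)$. This equation is cut out transversely: varying $v$ gives the directions orthogonal to $v$, and scaling $w$ gives the direction $v$. For each $b$ the solutions form the hypersurface $\norm{\nabla h_b(w)}=1$, which meets every ray once and is therefore a sphere. Over $O\cap O_1$ we have
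\begin{equation}\label{eq:overlap}
 F_0(b,v,w)=F_1(b,v)-h_{W(b)}\bigl(w-A_{W(b)}v\bigr).
\end{equation}
So there $F_0$ generates the graph of $dF_1$, with the same critical values.

Choose a function $\theta\colon B\to\R$ whose critical points all lie in $O_1$. For example, take a Morse function and move its critical points by a diffeomorphism. For each $s\geq0$, the functions $e^{s\theta}F_0$ and $e^{s\theta}F_1$ together generate an exact Lagrangian immersion
\[
 j_s\colon L\to T^*N .
\]
Here $L$ is a closed manifold, independent of $s$, which is an $S^{n-1}$-bundle over $B$.

\begin{Lemma}[compare \cite{OAI}]\label{lem:embed}
For large $s$ the immersion $j_s$ is an embedding.
\end{Lemma}

\begin{proof}
Over $O_1\times S^{n-1}$ the immersion is a graph. So we consider $b$ in the compact set $B\setminus O_1$, on which $\norm{d\theta}\geq\epsilon$ for some $\epsilon>0$. At a fiberwise critical point, Euler's identity gives $\inner{v,w}=2h_b(w)$, and so $F_0=h_b(w)$. The generated covector at $(b,v)$ is
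\[
 e^{s\theta(b)}\bigl(s\,h_b(w)\,d\theta-\partial_bh_b(w),\ \ w-2h_b(w)v\bigr).
\]
Suppose that $w$ and $w'$ give the same covector at the same point $(b,v)$, and put $\Delta=|h_b(w)-h_b(w')|$. The second component shows that $\norm{w-w'}=2\Delta$.

The map $w\mapsto\partial_bh_b(w)$ is homogeneous of degree $2$, so it extends to a $C^1$ map on $\R^n$. It therefore has a Lipschitz constant $c$, independent of $b$ and $s$, on a ball containing all the critical points. The first component now gives
\[
 s\epsilon\Delta\leq\norm{\partial_bh_b(w)-\partial_bh_b(w')}\leq2c\Delta .
\]
If $s>2c/\epsilon$, this forces $\Delta=0$ and hence $w=w'$.
\end{proof}

\subsection{The Gauss map}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $j=j_s$ for large $s$. It is homotopic to $j_0$ through Lagrangian immersions, so we may compute $g$ using $j_0$.

Shrink $O_1$ slightly and make a fiberwise affine change of the variable $w$. Then \eqref{eq:overlap} says that $(F_1,F_0)$ is a twisted generating function in the sense of \cite[Definition 2.9]{ACGK}, for a cover of $N$ by two open sets. Its twisting is the family of non-degenerate quadratic forms $-h_{W(b)}$ on the overlap.

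By \cite[Theorem 2.13]{ACGK}, the Gauss map of an immersion with a twisted generating function is the pullback of the map $N\to U/O$ which classifies the twisting. For a cover by two sets, this map factors through the suspension of the overlap. There it is adjoint, up to sign, to the map to $\Omega(U/O)\simeq\Z\times BO$ given by the negative eigenspaces of the forms. In our case these eigenspaces form the bundle $W^\perp$, pulled back from $S$, whose stable class is $-v_k$. So $g$ is the composition
\[
 L\longrightarrow B\xrightarrow{\ f\ }P\longrightarrow P/P_0=S^{4k+1}\longrightarrow U/O ,
\]
where the last map generates $\pi_{4k+1}(U/O)\cong\Z$.

Let $g_P\in[P,U/O]$ be the composition of the last two maps. The cofiber sequence $S^{4k}\to P\to S^{4k+1}\xrightarrow{p}S^{4k+1}$ shows that $g_P$ has order $p$. Hence $pg=0$ and $p\eta=0$. The fibers of $L\to B$ are $(n-2)$-connected, so $i$ lifts to a map $\tilde\imath\colon P\to L$. We have $\tilde\imath^*g=g_P\neq0$. So $g$ has order $p$, and it is non-zero on the $(4k+1)$-skeleton.

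Finally, $P$ is the suspension of a Moore space $P'$, and $\tilde\imath$ has an adjoint $P'\to\Omega L\subset\Lambda L$. By \eqref{eq:eta}, the pullback of $\eta$ to $P'$ is adjoint to $\pm g_P$. So $\eta\neq0$, and $\eta$ has order $p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
By (K1) and (K3), statement (4) is equivalent to the vanishing of all $K_{4k}(\Z)$ with $k\geq1$. So (4) implies (2) by Theorem~\ref{thm:1}, (2) implies (1) by \eqref{eq:eta}, and (1) implies (4) by Theorem~\ref{thm:2}. The equivalence of (2) and (3) is the theorem of Giroux and Latour, see \cite[Theorem 2.4]{ACGK}.
\end{proof}

\appendix
\section{The Algebraic $K$-Theory of the Integers}\label{app}

We state here the results about $K(\Z)$ that were used above. They are unconditional, since the Quillen--Lichtenbaum conjecture is a theorem of Voevodsky and Rost. A general reference is \cite[Chapter VI]{We}.

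For an odd prime $p$, let $A$ be the $p$-Sylow subgroup of the class group of $\Q(\zeta)$. Let $A^{(i)}\subset A$ be the eigenspace on which the Galois group acts by the $i$th power of the Teichm\"uller character. Then $A^{(0)}=0$, and the Kummer--Vandiver conjecture holds at $p$ exactly when $A^{(i)}=0$ for all even $i$.

\begin{enumerate}
\item[(K1)] For $k\geq1$ the group $K_{4k}(\Z)$ is finite of odd order \cite{RW}. It vanishes for $k=1$ \cite{Ro1} and for $k=2$ \cite{DEKM}.

\item[(K2)] There is a map of spectra from $K(\Z)$ to the fiber $J'$ of $c\circ(\psi^3-1)\colon KO_2\to KU_2$ which induces isomorphisms $K_i(\Z)\otimes\Z_2\to\pi_iJ'$ for $i\geq2$. This is B\"okstedt's model for $K(\Z)$; see \cite{Bo,RW} and \cite[Section 3]{Ro2}.

\item[(K3)] For $k\geq1$, an odd prime $p$ divides the order of $K_{4k}(\Z)$ if and only if $A^{(-2k)}\neq0$. See \cite{Ku} and \cite[Section VI.10]{We}.

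\item[(K4)] For $2\leq2k\leq p-3$, we have $A^{(-2k)}\neq0$ if and only if the element $\xi_k$ of \eqref{eq:xi} is a $p$th power in $\Q(\zeta)$. This is the eigenspace form of the class number formula for cyclotomic units, due to Mazur and Wiles. See \cite[Section 8.3 and Theorem 15.7]{Was}.

\item[(K5)] Let $p$ be odd and $1\leq k\leq(p-1)/2$, and suppose that $A^{(-2k)}=0$. Then $K(\Z)_p$ has a wedge summand equivalent to $\Sigma^{4k+1}\ell$, and the projection to it is an isomorphism on $\pi_{4k+1}$. This is due to Dwyer and Mitchell \cite{DM}. It is the summand called $y_{2k+1}$ in \cite[Section 2]{BM}, with the index read modulo $p-1$.
\end{enumerate}

\end{document}
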